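\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title{A Spectrum and a Katz--Mazur Theorem\\
for Singularities in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a function with an isolated critical point in characteristic $p$. We attach to $f$ a spectrum, consisting of as many rational numbers as the Milnor number. It is symmetric and satisfies a Thom--Sebastiani formula. Over a finite field, we prove that the Newton polygon of Frobenius on the local Fourier transform of the vanishing cycles of $f$ lies on or above the polygon of the spectrum, with the same endpoints. No tameness, nondegeneracy or lifting hypothesis is made, and $p$ is arbitrary.
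\end{abstract}

\section*{Introduction}

Suppose that $f:(\mathbb C^n,0)\to(\mathbb C,0)$ has an isolated critical point with Milnor number $\mu$. The Hodge filtration and the monodromy on its vanishing cycles determine $\mu$ rational numbers, the spectrum of $f$ (\cite{St}). By means of oscillatory integrals, Varchenko \cite{V} shows that the spectrum of $f(x)+g(y)$ consists of the sums of a spectral number of $f$ and one of $g$.

In \cite{Fu}, Fu carries this method to characteristic $p$. The oscillatory integrals become a Galois representation $W_f$ of dimension $\mu$, the local Fourier transform of the vanishing cycles, and one has $W_{f(x)+g(y)}\cong W_f\otimes W_g$. Illusie \cite{I2} proves the generalizations conjectured by Deligne. These results concern the monodromy and do not provide a spectrum. Over a finite field one expects a spectrum to control the $p$-adic valuations of the eigenvalues of Frobenius, as Hodge numbers do in Katz's conjecture, proved by Mazur (\cite{K2}, \cite{M}). But it cannot be borrowed from characteristic $0$. Already $x^p+x^{p+1}$ has wild monodromy, and its critical point splits in every lifting.

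We define a spectrum directly in characteristic $p$. Let $J$ be the Jacobian ideal. We solve the equation $dh+zh\,df=0$ modulo the Frobenius power $J^{[p]}$, in polynomials in $z$. The spectrum consists of the degrees of a minimal basis of solutions, divided by $p-1$. Our main result, Theorem \ref{main}, says that Frobenius on $W_f$ satisfies the Katz--Mazur inequality with respect to it. As a consequence, the Frobenius slopes and the Jordan blocks of the monodromy obey bounds that depend only on $n$, $\mu$ and $p$.

For exponential sums of nondegenerate polynomials, Newton polygons are bounded in \cite{AS}. For general singularities, Witt vector cohomology describes the slopes less than $1$ (\cite{BBE}, \cite{BE}). The complex with differential $d+z\,df$ in characteristic $p$ is studied by Ogus and Vologodsky \cite{OV}, and for isolated singularities by Pomerleano and Seidel \cite[\S 9]{PS}, who apply it to the complex monodromy.

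The proof uses the tensor power trick. By Fu's theorem, a sum of slopes of $W_f$ becomes a single slope in the local cohomology of a hypersurface $\sum_b f(x^{(b)})=0$. This step disposes of wild ramification. We then pass to rigid cohomology and expand the Frobenius operator in the manner of Dwork and Katz. The periods of an eigenvector, reduced modulo $p$, give a solution of small degree.

\section{Main result}

Let $k$ be a perfect field of characteristic $p$, and let $R=k[[x_1,\ldots,x_n]]$, with maximal ideal $\m$. Let $f\in\m^2$, put $f_i=\partial_if$ and $J=(f_1,\ldots,f_n)$, and assume that $\mu=\dim R/J$ is finite. The algebra
$$A=R/J^{[p]}=R/(f_1^p,\ldots,f_n^p)$$
has dimension $p^n\mu$. The commuting operators $\nabla_i=\partial_i+zf_i$ act on $A[z]$. Put
$$H_f=\{h\in A[z]\mid \nabla_1h=\cdots=\nabla_nh=0\}.$$
This is a saturated $k[z]$-submodule of $A[z]$, independent of the coordinates. We call a basis \emph{reduced} if its leading coefficients in $z$ are linearly independent over $k$.

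\begin{lemma}\label{basis}
The module $H_f$ has rank $\mu$ and has a reduced basis. The degrees $d_1\leq\cdots\leq d_\mu$ of a reduced basis depend only on $f$.
\end{lemma}

\begin{proof}
On $R[z]$ we have $\nabla_i^p=\partial_i^p+z^pf_i^p+z\,\partial_i^p(f)=z^pf_i^p$, which is zero on $A[z]$. Cartier's theorem on connections with zero $p$-curvature (\cite[5.1]{K1}) gives
\begin{equation}\label{cartier}
A\otimes k(z)=\bigoplus_{u\in\{0,\ldots,p-1\}^n}x^u\,H_f\otimes_{k[z]}k(z).
\end{equation}
So the rank is $\mu$. A basis with minimal sum of degrees is reduced, since a relation among the leading coefficients would allow us to lower one degree. For a reduced basis $(h_i)$ and $c_i\in k[z]$, we have
\begin{equation}\label{degree}
\deg\sum c_ih_i=\max_i\,(\deg c_i+d_i).
\end{equation}
Hence the elements of degree $\leq e$ form a space $H_{f,\leq e}$ of dimension $\sum_i(e+1-d_i)_+$, where $a_+=\max(a,0)$. This determines the $d_i$.
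\end{proof}

We define the \emph{spectrum} of $f$ to be the multiset of the numbers
$$\alpha_i=\frac{d_i}{p-1}\qquad(1\leq i\leq\mu).$$
It has the following properties, which are proved in \S 2.

\begin{theorem}\label{spectrum}
(i) We have $\alpha_i+\alpha_{\mu+1-i}=n$.

(ii) The spectrum of $f(x)+g(y)$ consists of the sums $\alpha_i(f)+\alpha_j(g)$.

(iii) Let $\nu_f(p)=\max\{j\mid f^j\notin\m^{[p]}\}$. Then $\min(\alpha_1,1)=\nu_f(p)/(p-1)$.

(iv) For every convex function $\phi:\mathbb R\to\mathbb R$,
$$\frac1\mu\sum_{i=1}^\mu\phi(\alpha_i)\leq\frac1{p^n}\sum_{u\in\{0,\ldots,p-1\}^n}\phi\Big(\frac{u_1+\cdots+u_n}{p-1}\Big).$$

(v) Give $x_j$ a positive rational weight $w_j$. Suppose that $f=f_0+(\text{terms of weight}>1)$, where $f_0$ has weight $1$ and has an isolated critical point. Define $\beta_1\leq\cdots\leq\beta_\mu$ by Steenbrink's formula
$$\sum_iT^{\beta_i}=\prod_j\frac{T^{w_j}-T}{1-T^{w_j}}.$$
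Then $p\beta_i-n<d_i<p\beta_i$. In particular $|\alpha_i-\beta_i|<n/(p-1)$.
\end{theorem}

The number $\nu_f(p)$ is the one used in \cite{MTW} to define the $F$-pure threshold. As $p$ grows, the distribution on the right of (iv) tends to the one that K. Saito \cite{Sa} compares with complex spectra.

Now let $k=\mathbb F_q$, and let $f$ be a function on a smooth $k$-scheme of dimension $n$, with an isolated critical point at a rational point $x$ of $f^{-1}(0)$. Fix a prime $\ell\neq p$, an isomorphism $\Ql\cong\overline{\mathbb Q}_p$, and a nontrivial character $\psi$ of $\mathbb F_p$. Put
$$V_f=R^{n-1}\Phi_f(\Ql)_x,\qquad W_f=\mathcal F^{(0,\infty')}(V_f),$$
where $\mathcal F^{(0,\infty')}$ is Laumon's local Fourier transformation. By \cite[2.4.3]{L} and Deligne's formula \cite[XVI 2.4]{DK},
$$\dim W_f=\dim V_f+\mathrm{Sw}(V_f)=\mu.$$
The \emph{slope} of a nonzero number is its $p$-adic valuation, normalized so that $q$ has slope $1$. Let $s_1\leq\cdots\leq s_\mu$ be the slopes of the eigenvalues on $W_f$ of a lifting of the geometric Frobenius. They do not depend on the lifting, because inertia acts quasi-unipotently.

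\begin{theorem}\label{main}
For $1\leq m\leq\mu$, we have
$$s_1+\cdots+s_m\geq\alpha_1+\cdots+\alpha_m,$$
with equality for $m=\mu$.
\end{theorem}

\begin{example}
Let $f=x^d$ with $d\geq2$ prime to $p$, so that $A=k[x]/(x^{p(d-1)})$. A reduced basis of $H_f$ is
$$x^{p(d-1-i)}\sum_{j=0}^{\lfloor pi/d\rfloor}\frac{(-zx^d)^j}{j!}\qquad(1\leq i\leq d-1).$$
Thus $d_i=\lfloor pi/d\rfloor$. If $p\equiv1\bmod d$, then $\alpha_i=i/d$. In this case the eigenvalues on $W_f$ are Gauss sums up to roots of unity (\cite[2.5.3.1]{L}), and $s_i=i/d$ by Stickelberger's theorem. By \cite{Fu} and Theorem \ref{spectrum} (ii), all the inequalities of Theorem \ref{main} are equalities for $x_1^{a_1}+\cdots+x_n^{a_n}$ if every $a_j$ divides $p-1$. Taking $d=p+1$, we also see that equality holds in Theorem \ref{spectrum} (iv) for $x_1^{p+1}+\cdots+x_n^{p+1}$.
\end{example}

\begin{corollary}
(i) We have $\alpha_1\leq s_i\leq n-\alpha_1$. If $R/(f)$ is $F$-pure, then $1\leq s_i\leq n-1$.

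(ii) Theorem \ref{spectrum} (iv) holds with $s_i$ in place of $\alpha_i$.

(iii) Let $r_1,r_2,\ldots$ be the sizes of the Jordan blocks of the logarithm of the unipotent monodromy on $V_f$. Then
$$r_j\leq n+1-2\alpha_1,\qquad\sum_j(r_j^3-r_j)\leq\frac{p+1}{p-1}\,n\mu.$$
\end{corollary}

\begin{proof}
For (i), take $m=1$ and $m=\mu-1$, and recall that $F$-purity means $\nu_f(p)=p-1$ (\cite{Fe}). Assertion (ii) follows from Theorem \ref{main} by Karamata's inequality.

An indecomposable quasi-unipotent representation of inertia of length $r$ has all its Jordan blocks of size $r$. The functor $\mathcal F^{(0,\infty')}$ preserves length and indecomposability, and does not decrease dimension (\cite[2.4.3]{L}). So the blocks of $V_f$ occur among those of $W_f$. A block of size $r$ in $W_f$ accounts for slopes $s,s+1,\ldots,s+r-1$, and these contribute at least $(r^3-r)/12$ to $\sum(s_i-n/2)^2$. Now apply (i), and (ii) with $\phi(s)=(s-n/2)^2$.
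\end{proof}

\section{Proof of Theorem \ref{spectrum}}

A \emph{horizontal form} is a $k[z]$-linear map $h:A[z]\to k[z]$ such that $h\circ\nabla_i=0$ for all $i$. We write it as $\sum h_jz^j$ with $h_j\in\mathrm{Hom}_k(A,k)$, which defines its degree. Denote the module of horizontal forms by $H_f^\ast$.

\begin{lemma}\label{forms}
The module $H_f^\ast$ has a reduced basis of degrees $d_1,\ldots,d_\mu$.
\end{lemma}

\begin{proof}
The algebra $A$ is free over $A_0=k[[x_1^p,\ldots,x_n^p]]/(f_1^p,\ldots,f_n^p)$, with basis the monomials $x^u$, $0\leq u_i<p$. As $A_0$ is a complete intersection, it has a linear form $\theta_0$ such that the pairing $\theta_0(ab)$ is perfect. For $a\in A$, let $\theta(a)$ be the value of $\theta_0$ on the coefficient of $(x_1\cdots x_n)^{p-1}$ in $a$. Then $\theta(ab)$ is a perfect pairing on $A$, and $\theta\circ\partial_i=0$. Hence $h(z)\mapsto\theta(h(-z)\,\cdot\,)$ is a bijection $H_f\to H_f^\ast$ which preserves degrees and reduced bases.
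\end{proof}

\begin{proof}[Proof of Theorem \ref{spectrum}]
(i) On the projective line with coordinates $(y:z)$, consider the maps
$$D_i=y\partial_i+zf_i:A\otimes\cO\to A\otimes\cO(1).$$
Every geometric fiber of $A\otimes\cO$ is free of rank $\mu$ over $\bar k[D_1,\ldots,D_n]/(D_1^p,\ldots,D_n^p)$. For $y\neq0$ this follows from Cartier's theorem. For $y=0$ it holds because $R$ is free of rank $\mu$ over $k[[f_1,\ldots,f_n]]$. So the common kernel $\mathcal H$ and the common cokernel $\mathcal Q$ of the $D_i$ on $A\otimes\cO$ are vector bundles, and $(D_1\cdots D_n)^{p-1}$ induces an isomorphism $\mathcal Q\cong\mathcal H(n(p-1))$. The sections of $\mathcal H(e)$ and $\mathcal Q^\vee(e)$ are the elements of degree $\leq e$ of $H_f$ and $H_f^\ast$. Therefore $\mathcal H\cong\mathcal Q^\vee\cong\bigoplus\cO(-d_i)$, and $d_i+d_{\mu+1-i}=n(p-1)$.

(ii) The algebra attached to $f+g$ is the tensor product of those attached to $f$ and $g$. The submodule $H_f\otimes_{k[z]}H_g$ of $H_{f+g}$ is saturated and has full rank, so it is all of $H_{f+g}$. The tensor product of reduced bases is reduced. This proves (ii). For the same reason $H_{f+g}^\ast=H_f^\ast\otimes_{k[z]}H_g^\ast$.

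(iii) Let $0\leq e\leq p-2$. An element $\sum_{j\leq e}h_jz^j$ lies in $H_f$ if and only if $dh_0=0$ and $dh_{j+1}=-h_j\,df$ for $j\leq e$, where $h_{e+1}=0$. The kernel of $d$ on $A$ is $A_0$. So the general solution of these equations is
$$h_j=\sum_{i\leq j}c_i\frac{(-f)^{j-i}}{(j-i)!}\qquad(c_i\in A_0,\ j\leq e+1),$$
subject to $h_{e+1}=0$. Thus $d_1\leq e$ if and only if $1,f,\ldots,f^{e+1}$ are linearly dependent over $A_0$. Since $A$ is free over the Artinian local ring $A_0$, this is equivalent to their dependence in $R/\m^{[p]}$, that is, to $\nu_f(p)\leq e$. Finally, $\nu_f(p)\leq p-1$ always holds.

(iv) Fix $e\geq0$. By (\ref{cartier}), the space $E=\bigoplus_ux^uH_{f,\leq e}$ has dimension $p^n\sum_i(e+1-d_i)_+$. It is stable under the $\nabla_i$, and its elements have degree $\leq e$. Let $a$ be the leading coefficient of an element of $E$ of degree $j$. Applying any $e+1-j$ of the operators $\nabla_i$ and taking the coefficient of $z^{e+1}$, we get $J^{e+1-j}a=0$. Since $A$ is free of rank $\mu$ over $k[f_1,\ldots,f_n]/(f_1^p,\ldots,f_n^p)$, the annihilator of $J^{e+1-j}$ has dimension $\mu\cdot\#\{u\mid|u|\leq e-j\}$. Here $u$ runs over $\{0,\ldots,p-1\}^n$ and $|u|=\sum u_i$. Summing over $j$ gives
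$$p^n\sum_i(e+1-d_i)_+\leq\mu\sum_u(e+1-|u|)_+.$$
A convex function on $\{0,\ldots,n(p-1)\}$ is an affine function plus a nonnegative combination of the functions $(e+1-\cdot\,)_+$. For affine functions, (iv) is an equality by (i).

(v) Identify $R$ with $\Omega^n=R\,dx$. Write $dx/x=dx_1\cdots dx_n/(x_1\cdots x_n)$, and give $dx_j$ the weight $w_j$. The $\beta_i$ are the weights of the graded space $\Omega^n/df_0\wedge\Omega^{n-1}$. They are symmetric about $n/2$ and lie in $(0,n)$. By successive approximation, a form of weight $\geq c$, where $c\geq n$, can be written as $df\wedge\eta$ with $\eta$ of weight $\geq c-1$.

Let $h$ be a horizontal form of degree $\leq e$. We have $h_j(d\eta)+h_{j-1}(df\wedge\eta)=0$ for all $j$. By descending induction, $h_j$ kills the forms of weight $\geq n+e-j$. The form $h_0$ also kills exact forms and $J^{[p]}\Omega^n$. So it factors through the Cartier operator $\Omega^n\to\Omega^n/J\Omega^n$, which sends $x^{pu}dx/x$ to $x^udx/x$, and the resulting semilinear form kills the forms of weight $\geq(n+e)/p$. The constant terms of a basis of $H_f^\ast$ are independent, since $H_f^\ast$ is saturated. Taking $e=d_i$, we find that at least $i$ of the $\beta_j$ are less than $(n+d_i)/p$. Thus $p\beta_i-n<d_i$. The other inequality follows by symmetry.
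\end{proof}

\section{Use of the Thom--Sebastiani theorem}

From now on $k=\mathbb F_q$, and $\cO$ denotes its ring of Witt vectors. The following lemma, proved in \S 4, produces a horizontal form from an eigenvalue of Frobenius.

\begin{lemma}\label{key}
Let $r\geq3$, and let $F\in k[x_1,\ldots,x_r]$ vanish to order at least $2$ at $0$ and have leading form $\sum x_i^D$, with $p\nmid D$. Let $Z\subset\mathbb A^r_k$ be its zero scheme. Let $G$ be a group of permutations of the variables which fixes a lifting of $F$ to $\cO[x]$, and let $\epsilon:G\to\{\pm1\}$ be a character. Let $s$ be an integer such that Frobenius has an eigenvalue of slope $s-1$ on the $\epsilon$-part of $H^{r-1}_{\{0\}}(Z_{\bar k},\Ql)$.

(i) We have $s\geq1$.

(ii) If $s\geq2$, there is a nonzero $h\in H_F^\ast$ of degree $\leq(p-1)s$ with the following property. If $\tau\in G$ satisfies $\epsilon(\tau)=-\mathrm{sgn}(\tau)$, then $h$ kills the reduction of every $g\in\cO[x]$ fixed by $\tau$.
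\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Identify the henselian local ring at the critical point with that of $\mathbb A^n$ at $0$. We first replace $f$ by a polynomial, using Tougeron's argument. The substitution $x_i\mapsto x_i+\sum_ju_{ij}f_j$ changes $f$ into
$$f+\sum_{i,j}(u_{ij}+Q_{ij}(x,u))f_if_j,$$
where the $Q_{ij}$ have order $\geq2$ in $u$. By Hensel's lemma, every element of $f+\m J^2$ is therefore obtained from $f$ by an automorphism. So we may assume that $f$ is a polynomial with leading form $\sum x_i^D$, where $D$ is large and prime to $p$.

By \cite[Lemma 2.1]{Fu}, the nearby cycles complex of $\mathcal L_\psi(t'f)$ at $t'=\infty$ is, near $0$, concentrated at $0$ and in degree $n$, and its stalk is canonically $W_f$. Nearby cycles commute with duality and with external tensor products (\cite[4.2, 4.7]{I1}). By duality, $W_f^\vee(-n)$ is the pull-back of $W_f$ under $t'\mapsto-t'$. Hence
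\begin{equation}\label{sym}
s_i+s_{\mu+1-i}=n.
\end{equation}
Together with Theorem \ref{spectrum} (i), this gives the equality for $m=\mu$.

Fix $m$, and let $N\geq3$ be a sufficiently divisible integer. Take $mN$ blocks $x^{(b)}$ of $n$ variables, arranged in $N$ groups of $m$ blocks, and put
$$F=\sum_{b=1}^{mN}f(x^{(b)}),\qquad r=nmN.$$
The group $G=(\mathfrak S_m)^N$ permutes the blocks within each group. It fixes the lifting of $F$ obtained from a lifting of $f$. The K\"unneth formula gives $W_F=W_f^{\otimes mN}$. Since $W_f$ sits in degree $n$, a transposition $\tau$ of two blocks acts as $(-1)^n$ times the exchange of the two factors. So $G$ acts on the quotient $(\bigwedge^mW_f)^{\otimes N}$ through the character $\epsilon$ with $\epsilon(\tau)=(-1)^{n+1}$. As a permutation of the variables, $\tau$ has sign $(-1)^n=-\epsilon(\tau)$.

By (\ref{sym}), the largest slope of $\bigwedge^mW_f$ is $\sigma=mn-(s_1+\cdots+s_m)$. The logarithm of the monodromy lowers slopes, so $\bigwedge^mW_f$ has a nonzero quotient with all slopes equal to $\sigma$. The determinant of this quotient has finite order on inertia. As $N$ is sufficiently divisible, a power of this determinant is an unramified character $\chi$ of slope $N\sigma$ which is a quotient of $(\bigwedge^mW_f)^{\otimes N}$. The functor $\mathcal F^{(0,\infty')}$ is fully faithful and takes $\chi$ to $\chi$ (\cite[2.4.3, 2.5.3.1]{L}). Hence $\chi$ is a quotient of the $\epsilon$-part of $V_F$.

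Let $i:Z\to\mathbb A^r$ be the zero scheme of $F$, let $j$ be the inclusion of its complement, and let $I$ be the inertia group. We work over $\bar k$. The complex $R\Gamma_{\{0\}}(\mathbb A^r,\Ql)$ is concentrated in degree $2r$, and $R\Gamma_{\{0\}}(\mathbb A^r,Rj_\ast\Ql)=0$. Therefore
$$H^{r-1}_{\{0\}}(Z,\Ql)=H^r_{\{0\}}(\mathbb A^r,j_!\Ql)=H^{r-1}_{\{0\}}(Z,i^\ast Rj_\ast\Ql).$$
We have $i^\ast Rj_\ast\Ql=R\Gamma(I,R\Psi_F\Ql)$. By duality, $R\Gamma_{\{0\}}(Z,R\Psi_F\Ql)$ vanishes in degrees $<r-1$ and is $V_F^\vee(1-r)$ in degree $r-1$. We get a $G$-equivariant isomorphism
$$H^{r-1}_{\{0\}}(Z,\Ql)\cong(V_F^\vee)^I(1-r).$$
Its $\epsilon$-part contains $\chi^{-1}(1-r)$. This character has slope $s-1$, where
$$s=r-N\sigma=N(s_1+\cdots+s_m).$$
We may assume that $s$ is an integer. It is positive by Lemma \ref{key} (i), so after doubling $N$ we have $s\geq2$. Let $h$ be the form given by Lemma \ref{key} (ii).

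Let $h^{(1)},\ldots,h^{(\mu)}$ be a reduced basis of $H_f^\ast$. The products $h^{(i_1)}\otimes\cdots\otimes h^{(i_{mN})}$ form a reduced basis of $H_F^\ast$. Choose $e_1,\ldots,e_\mu\in A\otimes k(z)$ with $h^{(i)}(e_j)=\delta_{ij}$. The coordinates of $h$ in this basis are the values $h(e_{i_1}\otimes\cdots\otimes e_{i_{mN}})$. Suppose that two indices in the same group coincide. A tensor $e\otimes e$ is a linear combination of tensors $a\otimes a$ and $a\otimes b+b\otimes a$, where $a,b$ are monomials, and these lift to symmetric polynomials over $\cO$. So the corresponding coordinate vanishes. As $h\neq0$, formula (\ref{degree}) gives
$$N(d_1+\cdots+d_m)\leq\deg h\leq(p-1)N(s_1+\cdots+s_m).\qedhere$$
\end{proof}

\section{Proof of Lemma \ref{key}}

In this section we write $n$ for $r$, and $f\in\cO[x]$ for the $G$-invariant lifting of $F$. Put $U=\mathbb A^n_k-Z$ and $K_0=\cO[1/p]$. The symbol $H$ denotes either geometric $\ell$-adic cohomology or rigid cohomology over $K_0$.

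For rigid cohomology we use finiteness, excision, purity, the comparison with Monsky--Washnitzer cohomology, and Poincar\'e duality (\cite{B1}, \cite{B2}). We also use that a smooth dagger affinoid over $K_0$ has finite dimensional de Rham cohomology (\cite[Theorem A]{GK}). By the open mapping theorem, its exact forms of top degree are then closed, and every linear form which kills them is continuous.

\begin{lemma}\label{trace}
For a quasi-projective scheme $X$ over a finite field, the alternating trace of Frobenius on $H^\ast(X)$ is the same rational number in both theories.
\end{lemma}

\begin{proof}
For smooth $X$, this follows from duality and the trace formula (\cite{EL}). Both theories satisfy descent for proper hypercoverings (\cite{T}; see also \cite[\S 3.3, \S 17.2]{CD}). So they have a Mayer--Vietoris sequence for each proper morphism which is a universal homeomorphism over an open subset, and $H^\ast(Y/\Gamma)=H^\ast(Y)^\Gamma$ for a finite group $\Gamma$. If $Y$ is smooth, the trace for $Y/\Gamma$ is thus the average of the traces for twisted forms of $Y$. By \cite[\S 5]{dJ}, $X$ receives a proper morphism from a disjoint union of such quotients which is a universal homeomorphism over a dense open subset. We conclude by induction on the dimension.
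\end{proof}

\begin{lemma}\label{vanishing}
In both theories, the following assertions hold.

(i) $H^i(Z)=0$ for $i\geq n$.

(ii) $H^i_{\{0\}}(Z)=0$ for $i<n-1$, and the map $H^{n-1}_{\{0\}}(Z)\to H^n_c(U)$ is injective.

(iii) For $i\geq n$, the weights of $H^i_{\{0\}}(Z)$ are $\geq n-1$.
\end{lemma}

\begin{proof}
(i) In $\ell$-adic cohomology this is Artin's theorem. In rigid cohomology, the tube of $Z$ is the union of the dagger affinoids $\{|x|\leq1,\ |f|\leq\eta\}$ for $\eta<1$. Their cohomology is finite dimensional, so $H^i(Z)$ is its inverse limit. It vanishes for $i>n$. It vanishes for $i=n$ as well, because polynomial $n$-forms are exact and dense.

(ii) Let $\overline Z$ be the projective closure of $Z$. Its hyperplane section $Z_\infty$ at infinity is smooth. So the singular locus $\Sigma$ of $\overline Z$ is a finite subset of $Z$. Put $Y=\overline Z-\Sigma$. By (i) and purity, the Gysin map
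$$H^{j-2}(Z_\infty)(-1)\to H^j_c(Y)=H^j(\overline Z)$$
is surjective for $j=n$ and bijective for $j>n$. By duality, the fiber of $R\Gamma(Y)\to R\Gamma(Z_\infty)$ has no cohomology in degrees $<n-1$. This fiber is the cone of $R\Gamma_\Sigma(Z)\to R\Gamma_c(Z)$. So for $i\leq n-1$, the group $H^i_\Sigma(Z)$ injects into $H^i_c(Z)=H^{i+1}_c(U)$. The last group vanishes for $i<n-1$, since $U$ is smooth and affine. Finally, $H^i_{\{0\}}(Z)$ is a direct summand of $H^i_\Sigma(Z)$.

(iii) By (i), $H^i_\Sigma(Z)$ is a quotient of $H^{i-1}(Z-\Sigma)$. As $Z-\Sigma$ is smooth, this group has weights $\geq i-1$, by Deligne's theorem and its $p$-adic analogue \cite{Ke}.
\end{proof}

We now work in rigid cohomology. By Lemma \ref{vanishing} (ii) and duality, we regard $H^{n-1}_{\{0\}}(Z)$ as a space of linear forms on $H^n(U)$, and hence on the overconvergent $n$-forms on $U$. All radii below lie in $p^{\mathbb Q}$.

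\begin{lemma}\label{local}
Let $\lambda\in H^{n-1}_{\{0\}}(Z)$ and $\eta<1$. There are $\rho<1$ and $M>0$ such that
$$\big|\lambda(x^u\,dx/f^t)\big|\leq M\rho^{|u|}\eta^{-t}\qquad(u\in\mathbb N^n,\ t\geq1).$$
\end{lemma}

\begin{proof}
We compute rigid cohomology on the Berkovich space $P$ of $\mathbb P^n_{K_0}$ (see \cite{LS}), with coefficients in the de Rham complex. The tube $T$ of $\overline Z$ is open in $P$. For $\kappa\leq1$, put $B_\kappa=\{|x|\leq1,\ |f|\geq\kappa\}$. Then $H^n_c(U)=H^n_{B_1}(P)$, and the pairing with $H^n(U)$ is the cup product followed by the trace on $H^{2n}(P)$.

The class $\lambda$ is represented by some $\xi\in H^{n-1}_S(T)$, where $S$ is closed in $T$ and contained in $\{|x|<1\}$. Its image in $H^n_{B_1}(P)$ is the boundary of $\xi$ for the pair of closed sets $B_1\subset B_1\cup S$. Choose $\kappa$ with $\eta<\kappa<1$. Our forms are regular near $B_\kappa$, so we may pass to $H^n_{B_\kappa}(P)$. There the class is the boundary of the restriction of $\xi$ to $S\cap\{|f|<\kappa\}$. The set $S\cap\{|f|\leq\kappa\}$ is compact. Hence this boundary comes from $H^n_Q(P)$, where $Q=S\cap\{|f|=\kappa\}$.

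Being compact, $Q$ lies in an affinoid $Q_1=\{|x|\leq\rho_1,\ |f|=\kappa\}$ with $\rho_1<1$. So on our forms $\lambda$ agrees with a linear form on the de Rham cohomology of the dagger affinoid $Q_1$. This linear form is continuous. In particular it is bounded for the supremum norm on the neighborhood $\{|x|\leq\rho,\ |f|\geq\eta\}$ of $Q_1$, where $\rho_1<\rho<1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
We first transfer the eigenvalue to rigid cohomology. In $\ell$-adic cohomology, $H^{n-1}_{\{0\}}(Z)$ is the stalk in degree $-1$ of the intersection complex of $Z$ at $0$. So its weights are $\leq n-2$ (\cite[5.3.2]{BBD}). Apply Lemma \ref{trace} to the twists of $Z$ and of $Z-\{0\}$ by the elements of $G$, over all finite extensions of $k$. We find that the $\epsilon$-part of $\sum(-1)^i[H^i_{\{0\}}(Z)]$ has the same virtual eigenvalues in both theories. By Lemma \ref{vanishing}, eigenvalues of weight $\leq n-2$ occur only for $i=n-1$. Hence the slope $s-1$ occurs in the $\epsilon$-part of the rigid group $H^{n-1}_{\{0\}}(Z)$.

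Let $K$ be the fraction field of the Witt vectors of $\bar k$, with valuation $v$ such that $v(p)=1$. By the Dieudonn\'e--Manin theorem, after tensoring with $K$ this $\epsilon$-part contains a vector $\lambda\neq0$ which the absolute Frobenius multiplies by $p^{s-1}$. We regard $\lambda$ as a $K$-valued linear form on $H^n(U)$. Lemma \ref{local} applies to it by linearity.

Let $\varphi$ be the lifting of the absolute Frobenius with $\varphi(x_i)=x_i^p$, and write $\varphi(f)=f^p+p\delta$. Let $C$ be Dwork's operator on overconvergent $n$-forms, that is, the trace along $\varphi$ (\cite[\S 3]{vdP}). It satisfies $C(\varphi(g)\omega)=gC(\omega)$. It sends $x^udx/x$ to $x^{u/p}dx/x$ if $p\mid u$, and to $0$ otherwise. Thus it maps $\cO[x]\,dx$ onto itself. On $H^n(U)$ it induces $p^n\varphi^{-1}$. Since Frobenius multiplies the duality pairing by $p^n$, we get
\begin{equation}\label{eigen}
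v(\lambda(C\omega))=s-1+v(\lambda(\omega)).
\end{equation}

For integers $t\geq1$, put
\begin{align*}
c(t)&=\min_{g\in\cO[x]}v\big(\lambda(g\,dx/f^t)\big),\\
a(t)&=c(t)+v((t-1)!),\\
b(t)&=s-1+c(pt)+v((t-1)!).
\end{align*}
The function $c$ is nonincreasing. It is not always infinite, because the forms $g\,dx/f^t$ span a dense subspace. By Lemma \ref{local}, we have $c(t)\geq-o(t)$. So $a$ and $b$ tend to infinity and have finite minima. Since $v((pt-1)!)=t-1+v((t-1)!)$, we have
\begin{equation}\label{ab}
b(t)=s-t+a(pt).
\end{equation}

Apply (\ref{eigen}) to the forms $g\,dx/f^{pt}$ and $g\,dx/\varphi(f)^t$, and use the expansions
$$\frac1{f^{pt}}=\sum_{i\geq0}\binom{t+i-1}{i}\frac{(p\delta)^i}{\varphi(f)^{t+i}},\qquad
\frac1{\varphi(f)^t}=\sum_{i\geq0}\binom{t+i-1}{i}\frac{(-p\delta)^i}{f^{p(t+i)}},$$
which converge in the ring of overconvergent functions. We get
\begin{align*}
s-1+c(pt)&\geq\min_{i\geq0}\Big(v\tbinom{t+i-1}{i}+i+c(t+i)\Big),\\
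c(t)&\geq s-1+\min_{i\geq0}\Big(v\tbinom{t+i-1}{i}+i+c(p(t+i))\Big).
\end{align*}
With $e_i=i-v(i!)$, these inequalities become
\begin{equation}\label{two}
b(t)\geq\min_{i\geq0}\big(e_i+a(t+i)\big),\qquad a(t)\geq\min_{i\geq0}\big(e_i+b(t+i)\big).
\end{equation}
We have $e_0=0$ and $e_i\geq1$ for $i\geq1$, also when $p=2$. So $a$ and $b$ have the same minimum. After multiplying $\lambda$ by a power of $p$, we may assume that it is $0$.

We claim that
\begin{equation}\label{window}
a(t)=0\quad\Longrightarrow\quad s\leq t\leq ps.
\end{equation}
Indeed, if $a(t)=0$, the second inequality in (\ref{two}) gives $b(t)=0$. Then (\ref{ab}) gives $t-s=a(pt)\geq0$. Next put $t'=\lceil t/p\rceil$. No multiple of $p$ lies in $[t,pt'-1]$, so $v((pt'-1)!)=v((t-1)!)$. As $c$ is nonincreasing, $a(pt')\leq a(t)=0$. Now (\ref{ab}) gives $s-t'\geq b(t')\geq0$, so $t\leq ps$. This proves the claim. Since $a(t)=0$ for some $t\geq1$, it also proves (i).

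Assume that $s\geq2$. For $t\geq1$ and $g\in\cO[x]$, the number $(t-1)!\,\lambda(g\,dx/f^t)$ is integral. Its reduction defines a linear map $\lambda_t:k[x]\to\bar k$. The $\lambda_t$ are not all zero, and by (\ref{window}) they vanish unless $s\leq t\leq ps$. By Lemma \ref{local}, they kill a power of $(x_1,\ldots,x_n)$, so they extend to $k[[x]]$. Since $\lambda$ kills exact forms,
$$\lambda_t(\partial_ig)=\lambda_{t+1}(g\,\partial_iF)\qquad(t\geq1).$$
As $s-1\geq1$, these relations say that
$$h=\sum_{t=s}^{ps}\lambda_t\,(-z)^{ps-t}$$
satisfies $h\circ\nabla_i=0$. It therefore kills the image of $\nabla_i^p=z^p(\partial_iF)^p$. So $h$ is a nonzero horizontal form of degree $\leq(p-1)s$, with coefficients in $\bar k$.

Finally, if $\tau\in G$ fixes $g\in\cO[x]$, then
$$\epsilon(\tau)\,\lambda(g\,dx/f^t)=\lambda\big(\tau^\ast(g\,dx/f^t)\big)=\mathrm{sgn}(\tau)\,\lambda(g\,dx/f^t).$$
This is an equality in characteristic $0$. So $\lambda(g\,dx/f^t)=0$ if $\epsilon(\tau)=-\mathrm{sgn}(\tau)$, and $h$ kills the reduction of $g$. Composing $h$ with a suitable $k$-linear map $\bar k\to k$, we obtain (ii).
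\end{proof}

\section{Questions and conjectures}

We have compared the spectrum with that of Steenbrink only in the situation of Theorem \ref{spectrum} (v). We expect the following general statement, which is not proved here.

\begin{conjecture}
Let $f\in\mathbb Z[x_1,\ldots,x_n]$ vanish at $0$ and have an isolated critical point there over $\mathbb C$, with Steenbrink spectrum $\beta_1\leq\cdots\leq\beta_\mu$ in $(0,n)$. Then $\alpha_i(f\bmod p)=\beta_i+O(1/p)$ as $p\to\infty$.
\end{conjecture}

For a fixed $p$, the spectrum can vary in a family with constant Milnor number. For $p$ odd, the functions $x^py+xy^p+cy^2$ all have $\mu=p^2$. By Theorem \ref{spectrum} (iii), we have $\alpha_1=0$ for $c=0$ and $\alpha_1\geq1/2$ for $c\neq0$.

Theorem \ref{spectrum} (iii) also shows that $\alpha_1\geq1$ exactly when the hypersurface is $F$-pure. One may ask whether larger values of $\alpha_1$ detect the higher $F$-singularities of Kawakami and Witaszek \cite{KW}. Another problem is to extend Theorem \ref{main} to nonisolated critical points.

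\end{document}
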